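\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{ex}[Thm]{Example}
\newtheorem{rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\partial}
\newcommand{\med}{\operatorname{med}}

\begin{document}
\title{Asymptotic Geometry of Discrete Interlaced Patterns:\\ Gibbs Measures in the Whole Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study all local limits of uniformly random lozenge tilings, that is, all extremal Gibbs measures on
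tilings of the plane. No invariance or density assumption is made. We prove that the \emph{total curvature} of such
a measure is $0$, $1$ or $2$. It is $0$ exactly for the translation invariant liquid measures and for
deterministic tilings with at most two types of lozenges. Otherwise the plane can be cut along frozen rays into at most six
\emph{ends}. Each end is given by an explicit construction from an Edrei function or a Laguerre--P\'olya function, and
the ends determine the measure. In curvature $2$ we also determine which ends can be combined. The main tool is an exact
identity which expresses the expected curvature of the stepped surface as a second derivative, in any direction, of a
nonnegative function.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Discrete Interlacing Sequences and Their Local Limits}
Let $e_1,e_2,e_3$ be unit vectors with sum zero, spanning the triangular lattice. A lozenge has \emph{type} $i$ if none of
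its sides is parallel to $e_i$. In a tiling, the lozenges of one type form a sequence of interlacing particle
configurations. The whole tiling is the projection of a stepped surface in $\R^3$. We mostly use a third description.

\begin{Def}
The six rays $\R_\pm e_i$ cut the plane into \emph{sectors} $S_1,\dots,S_6$, numbered cyclically. The type of a sector is
that of the lozenge with sides parallel to its two rays. Given a sector spanned by $a,b$, choose coordinates $(X,t)$ with
$a=(0,1)$ and $b=(1,1)$. The lozenges of the other two types form a \emph{family} of disjoint paths $t\mapsto x_i(t)+i$, where
\[
x_i(t+1)-x_i(t)\in\{0,1\},\qquad x_i\le x_{i+1}.
\]
Missing paths equal $\pm\infty$. The height is $h(X,t)=\max\{i:x_i(t)+i\le X\}$. A site $v=(X,t)$ is a \emph{cell},
written $c(v)=1$, if no path visits $(X+1,t)$; otherwise $c(v)=0$. Cells correspond to lozenges of the type of the sector.
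The cells between $x_i$ and $x_{i+1}$ form a \emph{terrace}. The \emph{slopes} of a path are
$\sigma_i^\pm=\lim_{t\to\pm\infty}x_i(t)/t$, when they exist.
\end{Def}

A probability measure on tilings is \emph{Gibbs} if it is invariant under changes of finitely many lozenges. Consider uniform
tilings of any domains, seen from any points whose distance to the boundary diverges. Every subsequential limit is
Gibbs. Every Gibbs measure is a mixture of extremal ones, and every extremal one is such a limit. So the extremal Gibbs
measures are the possible local behaviours of random tilings.

Sheffield \cite{She} and Kenyon, Okounkov and Sheffield \cite{KOS} found the translation invariant ones. For each triple
$\rho$ of positive lozenge densities there is one, the \emph{liquid} measure $\mu_\rho$. Aggarwal \cite{Agg} proved that it
appears at every liquid point of a limit shape. The boundary of the liquid region is less well understood. Duse and Metcalfe \cite{DM} showed that it can
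be very complicated even for Gelfand--Tsetlin patterns, and they predicted non-universal statistics on its
singular part. For its geometry in polygons see \cite{ADPZ}, and for processes at special boundary points see
\cite{OR,DJM,AJM}. The Edrei--Voiculescu theorem \cite{Ed,Vo,BO} classifies the Gibbs measures in a half-plane with frozen
boundary. Gibbs measures in the plane that are not translation invariant appear, for other weights, in \cite{BS,BdT}. We know of no
earlier classification in the whole plane.

\subsection{Total Curvature}
Let $\deg v$ be the number of lozenges at a vertex $v$, and put $\Sigma(v)=\E\deg v-4$. Up to the factor $-\pi/2$, this is
the expected Gaussian curvature of the stepped surface.

\begin{Thm}\label{T1}
Let $\mu$ be an extremal Gibbs measure. For $\phi\in C_c^\infty(\R^2)$ with $\phi(0)=1$, the limit
\[
\kappa=\lim_{r\to\infty}\sum_v\Sigma(v)\phi(v/r)
\]
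exists, is independent of $\phi$, and equals $0$, $1$ or $2$. It equals $0$ if and only if $\mu$ is liquid or is a point mass
at a tiling with at most two types of lozenges. If $\kappa>0$, then almost surely the tiling contains an infinite frozen cone.
\end{Thm}

\subsection{Introduction to the Geometry of Ends}
A \emph{cut} is a ray inside a sector such that, almost surely, some cone around it is eventually filled with lozenges of the type of
that sector. Cuts divide the plane into wedges. The \emph{width} of a wedge is the number of the rays $\R_\pm e_i$ that it contains.
The \emph{end} of $\mu$ in a wedge is its restriction to the tail $\sigma$-field of the wedge. We need three models.

\begin{Def}[Width 1]\label{D1}
An \emph{Edrei function} is
\[
\Phi(z)=\sum_k\phi_kz^k=e^{\gamma(z-1)}\prod_i\frac{1+\beta_i(z-1)}{1-\alpha_i(z-1)},\qquad
\alpha_i,\gamma\ge0,\quad 0\le\beta_i<1,\quad\sum(\alpha_i+\beta_i)<\infty .
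\]
It defines random interlacing partitions $\lambda^{(1)}\prec\lambda^{(2)}\prec\cdots$, in which each initial segment of length $n$ has
probability $\det[\phi_{\lambda^{(n)}_i-i+j}]_{i,j=1}^n$. The array $A(i,j)=\min\{n:\lambda_i^{(n)}\ge j\}-i$ is a nondecreasing map
$\N^2\to\{0,1,\dots,\infty\}$. It describes a stepped surface in an octant.
\end{Def}

\begin{Def}[Width 3]\label{D3}
Take $q\in(0,1)$, $n\ge0$, and an array $A$ as above with finite entries. Move it to $\{i\ge1,\ j>n\}$ and put $A=0$ for $j\le n$.
For $i>n$ and $k\ge0$ set $x_i^k(0)=A(i+k,i)$. With $x_n^k=-\infty$ and independent Bernoulli$(q)$ variables $\omega$, solve
\begin{equation}\label{sweep3}
x_i^k(t-1)=\med\big(x_{i-1}^{k+1}(t-1),\ x_i^k(t)-\omega_i^k(t),\ x_i^{k+1}(t-1)\big),\qquad t\le0 .
\end{equation}
The solution is unique (see Proposition \ref{W3}). The past of the model is $x^0$. The same construction with $A(i,i+k)$, $i\ge1$,
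and $1-q$ gives paths $\tilde x^0$. The future of the model is $x_i(t)=\tilde x_i^0(-t)+t$, $t\ge0$.
\end{Def}

\begin{Def}[Width 4]\label{D4}
Take a Laguerre--P\'olya function
\[
F(w)=e^{-\gamma_1w-\gamma_2w^2}\prod_k(1-\delta_kw)e^{\delta_kw},\qquad\gamma_1\in\R,\quad\gamma_2\ge0,\quad\delta_k<1,\quad\sum\delta_k^2<\infty .
\]
There is a unitarily invariant infinite Hermitian matrix $M$ with independent diagonal entries and $\E e^{wM_{nn}}=1/F(w)$ \cite{OV}.
Tilt the law of each corner by $\exp\sum_{n\text{ odd}}M_{nn}$. For $z_1\ge1$ and $z_2\le0$, let $\tau(z)$ be the $z_1$-th smallest
eigenvalue of the corner of size $z_1-z_2$. Put $\tau=-\infty$ for $z_1,z_2\le0$, and $\tau=+\infty$ for $z_2\ge1$.

The model consists of lozenges of one type, called \emph{beads}, indexed by the $z\in\Z^2$ with $z_1\ge1$ or $z_2\le0$. Bead $z$ lies in
column $z_1-z_2$ at a height $B(z)\in\Z+\frac12(z_1-z_2)$, possibly infinite, and $B$ increases in both coordinates. For $t\in\Z+\frac12(z_1-z_2)$,
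start from $\tau(z,t)=\max(\tau(z),0)$ at $t\in\{0,-\frac12\}$ and set
\begin{equation}\label{sweep4}
\tau(z,t-1)=\max\Big\{\tau(z,t),\ \min_{e=(1,0),(0,1)}\tau(z+e,t-\tfrac12)-\mathcal E(z,t)\Big\},
\end{equation}
with independent standard exponentials $\mathcal E$. If $\tau(z)<0$, then $B(z)=\inf\{t:\tau(z,t)=0\}$. The other beads are placed by
the mirror image of this rule under $\tau\mapsto-\tau$, $t\mapsto\frac12-t$, $z\mapsto(1-z_2,1-z_1)$.
\end{Def}

We call $\mu$ \emph{split} if some lattice line is almost surely crossed by no lozenge.

\begin{Thm}\label{T2}
Let $\mu$ be an extremal Gibbs measure with $\kappa>0$.
\begin{itemize}
\item If $\mu$ is split, then the plane consists of a deterministic strip, possibly unbounded or reduced to a line, and at most
two half-planes. The half-planes carry independent Gelfand--Tsetlin patterns with Edrei--Voiculescu laws.
\item Otherwise there are cuts whose wedges have widths $(1,1,1,1,1,1)$ if $\kappa=2$, and $(1,1,1,3)$ or $(1,1,4)$ if $\kappa=1$.
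Up to a lattice symmetry, each end is that of the model of the same width. The only exception is that a wedge of width $3$ may be frozen. These ends
determine $\mu$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{T3}
Place six models of width $1$ along the six rays, so that their edges are the six unbounded edges of one stepped surface. Suppose
that in each sector the slopes of the paths of the two neighbouring models are strictly separated, in the correct order. Then these are the
ends of an extremal Gibbs measure.
\end{Thm}

\begin{ex}
Take $\Phi\equiv1$ six times. The measures obtained include the deterministic monkey saddle, which has a single vertex of degree $6$. They also include the uniform tiling
of any hexagon, continued to the plane by six frozen regions.
\end{ex}

\begin{rem}
The parameters depend on the choice of cuts, since moving a cut across a path transfers that path to the neighbouring end. For
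$\kappa=1$ we prove that every measure is on the list and is determined by its data, but we leave open exactly which data occur.
Our results concern the lattice scale, and not further scaling limits such as the Airy process.
\end{rem}

Section 3 proves the curvature identity and a monotonicity formula. Sections 4 and 5 prove Theorem \ref{T1}, except for the frozen
cones, which are found in Section 6. Section 7 identifies the ends.

Several tools are borrowed. The curvature identity rests on the Lindstr\"om--Gessel--Viennot switching. Its use was suggested by the kinetic
analysis of zero-energy states in \cite{JOP,GMPS}. The interlacing step of Section 2.3 is the dynamics of \cite{War,BF}; see also \cite{Ton}.
The recursion \eqref{sweep4} is the exponential swap of \cite{PT}. Section 5.2 is an entropy argument of Mermin--Wagner type, as in \cite{FP}.

\section{Preliminaries}
\subsection{Limit Shapes and Concentration}
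From now on $\mu$ is extremal. It is therefore tail trivial, and it is the limit of uniform measures with typical boundary conditions \cite{Geo}.
Uniform measures increase stochastically with their boundary values, floors and ceilings \cite{CEP}. The height at a site has a
log-concave law \cite[Section 8.2]{She}. Hence it has exponential tails whenever the additive constant is fixed in a tail measurable way.

A height increment along a lattice path of length $n$ is sub-Gaussian about its mean, with variance $O(n)$. Indeed, superpose two independent tilings
of a finite domain. Given the loops, the difference of the two increments is a sum of at most $n$ independent signs.

A \emph{blow-down} is a subsequential limit $H$ of the mean surface, normalised at the origin and shrunk by a factor $R\to\infty$. Its lozenge densities
$\rho_i$ are given by $\dv_iH=\frac13-\rho_i$, where $\dv_i$ is the derivative along $e_i$. A \emph{facet} is a region where some $\rho_i=1$. By
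concentration, almost surely the rescaled sample is close to the rescaled mean at all large scales. We use three published results.
\begin{itemize}
\item On each disc, $H$ is the unique maximiser of the entropy with its boundary values. The entropy density vanishes where $\rho_1\rho_2\rho_3=0$, and is
positive and strictly concave elsewhere \cite{CKP}.
\item Up to a null set, the liquid set $\{\rho_1\rho_2\rho_3>0\}$ is open, and $H$ is $C^1$ there \cite[Theorem 1.3]{DS}.
\item If $x$ is liquid, then the tiling around $Rx$ converges in law to $\mu_{\rho(x)}$ \cite[Theorem 1.5]{Agg}.
\end{itemize}

\subsection{Few Paths Are Straight}
All statements about paths have mirror images under $x_i(t)\mapsto t-x_{-i}(t)$ and $x_i(t)\mapsto x_i(-t)+t$.

\begin{Lem}\label{straight}
Let $x_1\le\dots\le x_n$, $n\le T$, be uniformly distributed paths on $[0,T]$, given their endpoints, a floor and any ceilings. Let a line $\ell$ lie above
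the floor and the endpoints. Then $x_n\le\ell+CT^{2/3}n^{1/3}$ with probability at least $1-e^{-T^{1/3}}$.
\end{Lem}
\begin{proof}
We may assume that the slope $\sigma$ of $\ell$ is in $[0,1]$. Put $\Delta=C'T^{2/3}n^{1/3}$, and start $n$ non-colliding Bernoulli$(\sigma)$ walks together at $\lceil\ell(0)+\Delta\rceil$.
At a given time, the top walk has the law of a maximum of at most $\binom{T+n}n$ sums of independent Bernoulli variables, and the bottom walk that of a
minimum \cite{OC}. By Hoeffding's inequality all walks stay between $\ell$ and $\ell+2\Delta+1$, outside probability
$2T\binom{T+n}ne^{-2\Delta^2/T}$. Given their endpoints, and given that they stay above $\ell$, they are uniform, and so they dominate $x$.
\end{proof}

\begin{Cor}\label{taut}
Almost surely the following holds for all large $R$. Let $j<i\le j+R$, and let path $i$ cross $t=0$ within distance $R$ of the origin. Suppose $T\ge R$, and
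a line $\ell$ lies above $x_j$ on $[0,T]$ and above $x_i$ at times $0$ and $T$. Then $x_i\le\ell+CR^{2/3}(i-j)^{1/3}$ on $[0,R]$. The same holds with both intervals
replaced by $[-R,R]$.
\end{Cor}
\begin{proof}
At each scale only polynomially many paths and lines matter, so the Borel--Cantelli lemma applies to Lemma \ref{straight}. To pass from $T$ to $T/2$, raise the slope of $\ell$ by
$C((i-j)/T)^{1/3}$. These increments form a geometric series.
\end{proof}

\subsection{The Interlacing Step}
Fix $u\in(0,1)$. Given $x$ and independent Bernoulli$(u)$ \emph{coins} $\omega$, consider paths $x_i\le y_i\le x_{i+1}$ with
\begin{equation}\label{fwd}
y_i(t+1)=\med\big(x_i(t+1),\ y_i(t)+\omega_i(t),\ x_{i+1}(t+1)\big).
\end{equation}
We take the limit of the solutions started on $x_i(-n)$, or on $x_{i+1}(-n)$, as $n\to\infty$. We also consider the backward recursion
\begin{equation}\label{bwd}
x_i(t)=\med\big(y_{i-1}(t),\ x_i(t+1)-\omega_i'(t),\ y_i(t)\big).
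\end{equation}
A step is \emph{free} if its value depends on the coin, and \emph{forced} otherwise. Forced steps come in pairs. If $x_i(t+1)>y_i(t)$, then $x_i$ and $y_i$ both make
a $1$-step. If $x_{i+1}(t+1)=y_i(t)$, then $x_{i+1}$ and $y_i$ both make a $0$-step.

Let $h'$ be the height of $y$, and put $\eta=h-h'$ and $\bar\eta=c-\eta$. Write $\nabla_af(v)=f(v)-f(v-a)$. Counting steps and cancelling the forced pairs gives
\begin{equation}\label{birth}
\nabla_a\eta(v)=1\{\text{free $1$-step of $y$ from }v-a\}-1\{\text{free $1$-step of $x$ into }v+b-a\}.
\end{equation}
The same formula holds for $\nabla_b\bar\eta$, with $0$-steps.

Let $D$ be $\{t\le0\}$ or $\{2t\le X\}$. Its \emph{rim} consists of the top site of each column. A law is \emph{Gibbs for a weight} if finite changes multiply it by the ratio of weights.

\begin{Lem}\label{step}
Let $x$ be defined on $D$, and let $\xi$ be further random data. Suppose $(x,\xi)$ is Gibbs for a local weight which involves only $\xi$ and the values of $h$ on the rim.
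Suppose that every finite path of $x$ has infinitely many forced steps. Then:
\begin{enumerate}
\item[(i)] $x$ solves \eqref{bwd} with independent Bernoulli$(u)$ coins, which are independent of $(y,h|_{\rm rim},\xi)$.
\item[(ii)] This triple is Gibbs for the old weight multiplied by
\begin{equation}\label{rim}
\prod_{v\in D,\ v+a\notin D}u^{\eta(v)}\prod_{v\in D,\ v+b\notin D}(1-u)^{\bar\eta(v)}.
\end{equation}
The constraint on the rim is $h'(v)\le h(v)\le h'(w)+1$, where $w$ is the rim site to the left of $v$.
\end{enumerate}
\end{Lem}
\begin{proof}
The remote past of $y$ depends only on the remote past of $x$ and $\omega$. So $(x,y,\xi)$ is Gibbs, with an extra factor $u$ or $1-u$ for each free $1$-step or $0$-step of $y$.
By \eqref{birth}, we may use the free steps of $x$ instead, at the price of \eqref{rim}. Let $\omega'$ be the step of $x$ when it is free, and a fresh coin otherwise.

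The constraint says that $x_i$ enters $D$ between $y_{i-1}$ and $y_i$. Thus \eqref{bwd} recovers $x$ from $(y,h|_{\rm rim},\xi,\omega')$. A finite change of these variables moves finitely many paths of $x$.
Going back in time, the discrepancy in such a path eventually cannot increase. It drops by one whenever the original path is forced against its coin, which happens infinitely often. So finite changes of the two sets of variables correspond.
In the new variables, the weight is the weight in (ii) times the product weight of $\omega'$. This gives both claims.
\end{proof}

If $x_i$ has only finitely many forced steps, then in the remote past the steps of $y_i$ are at most its coins, and those of $y_{i-1}$ are at least its coins. By the law of large numbers this is impossible if
$x_{i+1}$ is finite with $\liminf_{t\to-\infty}x_{i+1}(t)/t>u$. It is also impossible if $x_{i-1}$ is finite with $\limsup_{t\to-\infty}x_{i-1}(t)/t<u$.

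\section{The Curvature Identity}
\subsection{Exit Probabilities}
Start a random walk at a cell $v$, with steps $-a$ and $-b$ of probabilities $1-u$ and $u$. Stop it at the first site that is not a cell. It leaves its terrace on the left if the last step is $-b$, and on the right otherwise.
Given the tiling, let $m^L,m^R,m^\infty$ be the probabilities of leaving on the left, on the right, and never. They vanish off the cells.

Put $\chi=1$ on a terrace with no left wall, and $\chi=0$ on a terrace with only a left wall. On the other terraces put $\chi=1\{t<0,\ X>ut\}$. Define
\[
m_u=m^L+\chi m^\infty,\qquad D_u=(1-u)\nabla_a+u\nabla_b .
\]
The monotone coupling of the walks shows that $m_u$ is nondecreasing in $u$. We call the sector \emph{exact} if almost surely no terrace with two walls contains a cone in $\{t<0\}$.

\begin{Lem}\label{ident}
For almost every $u$, the function $d_u=\E[D_um_u-u\nabla_bc]$ satisfies $\sum_v\phi(v/R)d_u(v)=o(R)$ for all $\phi\in C_c^\infty$. If the sector is exact, then $d_u=0$ for almost every $u$.
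\end{Lem}
\begin{proof}
Conditioning on the first step of the walk gives
\[
(D_um^L-u\nabla_bc)(v)=(1-c(v))\big[u(c-m^L)(v-b)-(1-u)m^L(v-a)\big].
\]
We claim that
\begin{equation}\label{switch}
(1-u)\,\E[(1-c(v))m^L(v-a)]=u\,\E[(1-c(v))m^R(v-b)].
\end{equation}
On the left side, a path $x_i$ arrives at $v+b-a$ by a $1$-step, and a walk started just to its right hits $x_i$ before $x_{i+1}$. Add a final $0$-step to the walk. Then the walk and the path
bound a finite lens. Exchange the two sides of the lens. Now $x_i$ arrives by a $0$-step, and a walk started just to its left hits $x_i$ before $x_{i-1}$.
This is a bijection which changes finitely many lozenges. The two sides of the lens have the same Bernoulli weight, so \eqref{switch} follows.

Since $m^\infty$ is harmonic for the walk on the cells, $d_u(v)$ is therefore the expectation of
\begin{align*}
&(1-c(v))\big[u((1-\chi)m^\infty)(v-b)-(1-u)(\chi m^\infty)(v-a)\big]\\
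&\quad+c(v)\big[(1-u)m^\infty(v-a)\nabla_a\chi(v)+u\,m^\infty(v-b)\nabla_b\chi(v)\big].
\end{align*}
Terraces with at most one wall contribute nothing. For almost every $u$, almost surely, a terrace with two walls allows escape only if it contains a cone around the half-line $X=ut$, $t<0$.
This proves the second claim.

There is at most one such terrace, and its contribution to the sum is $O(R)$. The wall terms vanish for $t\to-\infty$ by the choice of $\chi$. For $t\to+\infty$ they tend to zero, because an escaping walk must cross a bounded interval at $t=0$.
Along $X=ut$ we have $m^\infty\to1$, so the other terms are asymptotic to $D_u1\{X>ut\}$. Their sum against $\phi(\cdot/R)$ is $o(R)$, by summation by parts. Dominated convergence completes the proof.
\end{proof}

Write $m=\E m_u$ and $\bar m=\E c-m$. Let $p(v,du)\ge0$ be the Stieltjes measure of $m$ on $[0,1]$, with atoms at the endpoints making its mass $\E c(v)$. In the exact case the lemma says that
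$(1-u)\nabla_am=u\nabla_b\bar m$. Differentiating in $u$ gives $D_up=\nabla_am+\nabla_b\bar m$ on $(0,1)$. Hence
\begin{equation}\label{first}
\nabla_am=uD_up,\qquad\nabla_b\bar m=(1-u)D_up,
\end{equation}
and then
\begin{equation}\label{curv}
D_u^2\,p=\nabla_a\nabla_b\E c\;du=\Sigma\,du .
\end{equation}
This holds on $[0,1]$, since $D_0$ and $D_1$ annihilate the two atoms. The last equality is an inspection of the vertex types: $\deg v-4$ is the number of acute corners minus the number of obtuse corners of cells at $v$.

Without exactness, pass to a weak-$*$ limit of $m$ along a blow-down. Then \eqref{first} and \eqref{curv} hold for the limit, with derivatives in place of differences and with
$\Sigma=\dv_1\dv_2\dv_3H=-\dv_j\dv_k\rho_i$. Here area is normalised so that lattice sites have density one.

\subsection{A Monotonicity Formula}
Apply this to $S_1,S_2,S_3$, and replace $u$ by the direction $\theta\in[0,\pi]$ of $(1-u)a+ub$. We get one measure $p(x,d\theta)$ of bounded mass. Put $s=x\cdot\theta$ and $y=x\cdot\theta^\perp$.
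For a blow-down, \eqref{curv} becomes
\[
\dv_s^2p=c_0\Sigma\,d\theta,\qquad c_0=2/\sqrt3 .
\]
We use smooth test functions $\psi(\theta,s,y)=\psi(\theta+\pi,-s,-y)$ such that $\dv_s\psi$ has compact support and $|\dv_\theta^j\dv_y^k\psi|\le C_{jk}(1+|y|)^{-2-k}$.
Let $\Psi(x)=c_0\int_0^\pi\psi\,d\theta$. In polar coordinates one sees that $|\nabla^k\Psi|\le C_k(1+|x|)^{-1-k}$. So $\langle\Sigma,\Psi\rangle$ is defined by moving two derivatives onto $\Psi$.
By the Radon inversion formula, every $\Psi\in C_c^\infty$ comes from a $\psi$ that does not depend on $s$.

A subscript $r$ denotes dilation of $x$ by the factor $r$. With $\psi^0=(1+y^2)^{-1}$, set
\[
\langle x\rangle=\sqrt{|x|^2+r^2},\qquad g=e^{-\langle x\rangle/T},\qquad M(r,T)=T^{-2}\langle p,g\psi^0_r\rangle,\qquad K(r)=\langle\Sigma,r/\langle x\rangle\rangle .
\]
Then $\langle\Sigma,\Psi^0_r\rangle=c_0\pi K(r)$. Since $p\ge0$, we have $M(r,T)\le e^{r'/T}M(r',T)$ for $r\le r'$.

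\begin{Lem}\label{mono}
If $S_1,S_2,S_3$ are exact and $1\le r\le T\le r^2$, then
\[
\langle\Sigma,\Psi_r\rangle=r^{-2}\langle p,(\dv_s^2\psi)_r\rangle+T^{-2}\langle p,g\psi_r\rangle+O\Big(\frac rT\log\frac{2T}r+\frac T{r^2}M(r,T)\Big).
\]
For a blow-down of any $\mu$, this holds for all $T\ge r>0$, without the last error term.
\end{Lem}
\begin{proof}
Test the equation against $g\psi_r$. We have $|\nabla^2((g-1)\Psi_r)|\le C\min(\langle x\rangle/T,1)\,r\langle x\rangle^{-3}$. So removing $g$ on the side of $\Sigma$ costs the first error term. Next,
\[
\dv_s^2g=\frac g{T^2}-g\,(y^2+r^2)\Big(\frac1{T^2\langle x\rangle^2}+\frac1{T\langle x\rangle^3}\Big),\qquad|\psi_r|\le\frac{Cr^2}{y^2+r^2}.
\]
So the second part of $\dv_s^2g$ contributes $O(r/T)$. The cross term, and the removal of $g$ from $g\,\dv_s^2\psi_r$, also cost $O(r/T)$.

In the discrete case, replacing the adjoint of $D_u^2$ by a second derivative costs $O(|\dv_s\nabla^2(g\psi_r)|+|\nabla^4(g\psi_r)|)$. This is $O(g\psi^0_r/(Tr^2))$, plus $O(r^{-3})$ on a disc of radius $O(r)$.
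\end{proof}

\section{Limit Shapes at Infinity}
\begin{Prop}\label{delta}
For a blow-down, $K$ is nonnegative and nondecreasing. If $K$ is a constant $\kappa$, then $\Sigma=\kappa\delta_0$, and $\dv_sp=0$ on $\{y\ne0\}$.
\end{Prop}
\begin{proof}
For $\psi$ independent of $s$, Lemma \ref{mono} gives $\langle\Sigma,\Psi_r\rangle=\lim_TT^{-2}\langle p,g\psi_r\rangle$. This proves the first claim.

If $K$ is constant, then the limit is zero for $\psi^1=\psi^0_2-\psi^0$, which is positive for $y\ne0$. Since $|\psi_r-\psi|\le\eps\psi^0+C_\eps\psi^1$, the value $\langle\Sigma,\Psi_r\rangle$ does not depend on $r$.
So $\Sigma$ is a homogeneous distribution of degree $-2$. Away from the origin it equals $\Sigma_0(\arg x)|x|^{-2}$, where $\Sigma_0$ is a distribution of mean zero.

Take smooth $w(\theta)\ge0$ supported in a short arc, and smooth $f(y)\ge0$ with compact support not containing $0$. Let $P(s)\ge0$ be the integral of $wfp$ over $\theta$ and $y$. Then
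\[
P''(s)=(A+o(1))s^{-2}\quad\text{as }s\to\infty,\qquad A=c_0\int w\Sigma_0\int f .
\]
As $wf\le C\psi^1$, the limit of $P'$ at infinity is $0$. Hence $P(s)=-(A+o(1))\log s$, and so $A\le0$. The same argument applies as $s\to-\infty$. Thus $\Sigma_0\le0$, which forces $\Sigma_0=0$ and $\Sigma=\kappa\delta_0$.
Now $P''=0$ and $P\ge0$, so $P$ is constant.
\end{proof}

\begin{Prop}\label{cones}
If $K\equiv\kappa$ for a blow-down $H$, then one of the following holds.
\begin{itemize}
\item[(L)] $\kappa=0$, and $H$ is affine and liquid.
\item[(0)] $\kappa=0$, and some $\rho_i$ vanishes identically.
\item[(1)] $\kappa=1$, and three consecutive sectors are facets of their own types. In the complementary half-plane, the type of the middle sector has density zero.
\item[(2)] $\kappa=2$, and all six sectors are facets of their own types.
\end{itemize}
\end{Prop}
\begin{proof}
Let $y_i$ be a linear coordinate that is constant along $e_i$. On an open convex set not containing $0$ we have $H=\sum g_i(y_i)$, because $\dv_1\dv_2\dv_3H=0$ there.

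\emph{Suppose the liquid set is not empty.} By \eqref{first} and Proposition \ref{delta}, $\dv_am=\dv_b\bar m=0$ where $y\neq0$. So the function $q_i=m(\cdot,1-)-m(\cdot,0+)\le\rho_i$ is constant on each sector.
At liquid points $q_i=\rho_i$. Indeed the local limit is $\mu_\rho$, which has no half-line of cells, so the walk leaves on the right as $u\to0$ and on the left as $u\to1$.
On a sector $S$ meeting the liquid set we get $\sum q_i=1$, and therefore $\rho=q$ is constant on $S$.

On the union of $S$ with an adjacent sector, $H$ is then affine plus a function of the coordinate transverse to their common ray. Compare $H$ with its transverse chord on long rectangles along that ray. The chord is liquid, so strict concavity shows that $H$ is affine on both sectors.
Going around the origin gives (L).

\emph{Suppose the liquid set is empty.} Then $H$ has zero entropy, so it is the only admissible function on any disc with its boundary values. No bounded piece can be removed from or added to the solid below the surface.
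Therefore every point of the surface lies on half-lines of the surface in some directions $+e_i$ and $-e_j$. In particular, suppose exactly one density $\rho_i$ vanishes at a point of differentiability. Then $\rho_i$ vanishes on the whole line through that point in direction $e_i$.

Assume first that $\rho_1=0$ on a set of positive measure of lines in direction $e_1$. We have $\rho_1=\kappa1_S+f(y_2)+f'(y_3)$, where $S$ is either sector of type $1$. Choose $S$ disjoint from a positive measure of these lines.
Then $f$ has an interval of periods, so $\rho_1=\kappa1_S$ and $\kappa\le1$. If $\kappa=0$ we get (0), and if $\kappa=1$ we get (1).

Let $0<\kappa<1$, and say $S$ is spanned by $e_2,-e_3$. Exactly one other density vanishes at almost every point of $S$. So by the same argument, say, $\rho_2=\kappa1_{S'}$ for a sector $S'$ of type $2$. The equation $-\dv_1\dv_2\rho_3=\kappa\delta_0$ forces $S'$ to be spanned by $e_1,-e_3$.
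Then the point $-e_3$ has no half-line in any direction $-e_j$, a contradiction.

In the remaining case all $\rho_i$ take only the values $0$ and $1$. Consider a half-plane $\pm y_1>0$. There $\rho_2$ is a sum of functions of the independent variables $y_1,y_3$, so one of $g_1',g_3'$ is constant. Likewise one of $g_1',g_2'$ is constant.
If $g_1'$ is not constant, then $\rho_1=0$ on the half-plane, a case already treated. Otherwise, arguing in all six half-planes, $H$ is affine on each sector. It is then the neighbourhood of a vertex of degree $4+\kappa$ in a stepped surface. Degrees $4,5,6$ give (0), (1), (2).
\end{proof}

\begin{Cor}\label{kappa}
The function $K$ of $\mu$ has a limit $\kappa\in\{0,1,2\}$, and every blow-down has $\Sigma=\kappa\delta_0$.
\end{Cor}
\begin{proof}
The function $r\mapsto K(e^r)$ is bounded and Lipschitz. All limits of its translates are nondecreasing, and the constant ones are integers. Suppose it does not converge. Then it descends infinitely often from some non-integer level $\alpha$ to a fixed lower level,
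staying at most $\alpha$ during each descent. By monotonicity of the limits, it stays close to $\alpha$ on longer and longer intervals. This gives the constant limit $\alpha$, a contradiction.
\end{proof}

This proves the first assertion of Theorem \ref{T1}. If some blow-down satisfies (L), then $\mu=\mu_\rho$ by \cite{Agg}, applied at the origin.

\section{Measures of Curvature Zero}
In this section $\kappa=0$ and some blow-down satisfies (0). We show that $\mu$ is a point mass.

\subsection{A Type with Narrow Terraces}
\begin{Lem}\label{thin}
For one of $S_1,S_2,S_3$ the following holds on discs $B_r$ of radius $r$. First, $\sum_{v\in B_r}p(v,[\frac18,\frac78])=O(r^{1.2})$. Second, with probability at least $1-e^{-r^c}$, no row of $B_r$ contains $r^{1/4}$ consecutive cells.
\end{Lem}
\begin{proof}
All sectors are exact. Otherwise, on some cone, $p$ has in every blow-down an atom of fixed mass at the radial direction $u=X/t$. This would give $\liminf_TM(r,T)>0$, and so $\kappa>0$.

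Apply Lemma \ref{mono} at $r$ and $2r$, with $T=r^{1.9}$ and any centre. We get
\[
K(r)\le(1+Cr^{-0.1})\max(K(2r),0)+Cr^{-0.8}.
\]
Since $K\to0$, iteration gives $K(r)\le Cr^{-0.8}$, and hence $M(r,T)\le Cr^{-0.8}$. All constants are uniform in the centre.

The lemma now gives $\langle\Sigma,\Psi_r\rangle=O(r^{-0.8})$ for $\Psi\in C_c^\infty$. By dyadic decomposition this extends to all our test functions. A further application gives $\langle p,(\dv_s^2\psi)_r\rangle=O(r^{1.2})$.
Every smooth compactly supported function of $(\theta,x)$ is of the form $\dv_s\psi$, so this bounds $D_up$ weakly.

Write $f\approx0$ if $\sum_vf(v)\phi((v-v_0)/r)=O(r^{0.2})$ for all $\phi\in C_c^\infty$, uniformly in $v_0$. Let $m^w=\int mw\,du$, where $w$ is a smooth probability density with compact support in $(0,1)$. By \eqref{first},
\[
\nabla_am^w\approx0,\qquad\nabla_b(\E c-m^w)\approx0 .
\]
If $f$ is bounded and $\nabla f\approx0$, then its smooth averages at scales $r$ and $2r$ differ by $O(r^{-0.8})$. So they equal a constant $[f]$ up to $O(r^{-0.8})$, uniformly in the centre.
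This applies to $m^w-m^{w'}$. Call a type \emph{thin} if $[m^w-m^{w'}]=0$ for all $w,w'$. A thin type satisfies the first claim, and by (0) a thin type exists.

Let $\rho_k$ now denote the lattice densities. After choosing $w$ for each type, we have $\rho_k=\rho_{ki}+\rho_{kj}$ with nonnegative terms and $\nabla_i\rho_{ki}\approx0$. Put $Q_i=\rho_{ji}+\rho_{ki}$. Then $\nabla_iQ_i\approx0$, and
\[
\nabla_jQ_i\approx-\nabla_k\rho_{ji}+\nabla_j\rho_{ki}\approx-\nabla_k\rho_j+\nabla_j\rho_k\approx0 .
\]
So the constants $[Q_i]$ exist, and they sum to $1$. We can choose a thin type $k$ with $[Q_k]>0$. This is clear if all types are thin. If $j$ is not thin, then a suitable $w$ bounds the averages of $\rho_{jk}$ from below, for any thin $k$.

As $Q_k\le\rho_i+\rho_j$, all large averages of $\rho_k$ are bounded away from $1$. A row of $n$ consecutive cells is the side of a triangle of cells. The second claim now follows from concentration.
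\end{proof}

\subsection{An Entropy Argument}
Use the sector given by Lemma \ref{thin}. Almost surely its terraces have width at most $C|v|^{1/4}$ at distance $|v|$. So all paths are finite and no walk escapes. Hence \eqref{fwd} has a unique solution. If we attach the coins to sites, then $\eta(v)$ is the indicator
that the walk from $v$, driven by these coins, leaves on the left. A path with finitely many forced steps must have past slope exactly $u$, by the remark after Lemma \ref{step} and the bound on widths. So Lemma \ref{step} applies for almost every $u$.

\begin{Lem}\label{MW}
For almost every $u\in[\frac14,\frac12]$ we have $m_u=m_{u+1/4}$ almost surely.
\end{Lem}
\begin{proof}
Let $0\le\vartheta\le\frac14$ be smooth, supported in the unit disc, and equal to $\frac14$ near $0$. Give the coin at $v$ the parameter $\varpi(v)=u+\vartheta(v/r)$. The law of $(x,y)$ acquires a density $Z$, which is a product over the free steps of $y$.
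Let $Z'$ be the same product over the free steps of $x$. By Lemma \ref{step}(i), $\E_u[Z'\mid y]=1$. So the relative entropy $\mathcal H$ of the new law of $y$ with respect to the old one is at most $\E_\varpi\log(Z/Z')$. By \eqref{birth},
\[
\log\frac Z{Z'}=\int dw\sum_v1\{u<w<\varpi(v)\}\Big(\frac{\nabla_a\eta(v)}w-\frac{\nabla_b\bar\eta(v)}{1-w}\Big).
\]
By Lemma \ref{ident}, the bracket has mean zero if $\eta$ is replaced by $m_w$. Subtract this and sum by parts:
\[
\mathcal H\le\frac Cr\sum_{v\in B_{2r}}\ \sup_{|w-\varpi(v)|\le C/r}\big|\E_\varpi\eta(v)-\E m_w(v)\big| .
\]

Put $\delta=r^{-0.24}$. Couple the inhomogeneous walk from $v$ monotonically with the walks of parameters $\varpi(v)\pm\delta$, for $r^{3/4}$ steps. It stays between them. With probability $1-e^{-r^c}$ it ends at distance more than $r^{1/2}$ from both.
If it has left the terrace on one side, then so has the walk on that side. If it has not left, then the other two have left on their respective sides, because terraces are narrow.

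So the supremum is at most $\E(m_{\varpi(v)+\delta}-m_{\varpi(v)-\delta})(v)+Ce^{-r^c}$. Integrating over $u$ and using Lemma \ref{thin},
\[
\int_{1/4}^{1/2}\mathcal H\,du\le Cr^{-1}\delta\,r^{1.2}+o(1)\longrightarrow0 .
\]
Near the origin, the new law of $y$ converges to its law for the parameter $u+\frac14$. So the two parameters give the same law of the tiling $y$. Therefore $\E(m_{u+1/4}-m_u)$ is constant in $v$. By Lemma \ref{thin} the constant is zero.
\end{proof}

If the walk from a cell $v$ can leave on both sides, then $m_u(v)$ is strictly increasing in $u$. So almost surely, for each cell $v$, one of the half-lines $v-\N a$ and $v-\N b$ consists of cells.

Suppose a corner of $x_i$ can be flipped with positive probability. Apply the previous sentence to the flipped cell, before and after the flip. We find that in the past $x_{i+1}$ stays bounded below, while $x_{i-1}$ has slope $1$. This contradicts the bound on widths.

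So almost surely there are no flips. The tiling is then tail measurable, and $\mu$ is a point mass. There are no vertices of degree $3$, so $\Sigma\ge0$, and $\kappa=0$ shows that all degrees are $4$.
The boundaries between lozenges of different types are then whole lines which do not cross. Hence at most two types occur. Conversely, liquid measures and such tilings clearly have $\kappa=0$.

\section{Open Sectors}
From now on $\kappa\ge1$, so every blow-down satisfies (1) or (2). Label the paths so that $h(0)=0$. A sector is \emph{open} if all its finite paths have slopes $\sigma_i^+$, and these are not all equal.
An open sector contains a cut, by tail triviality. By the description in (1) and (2), it is then a facet of its own type in every blow-down.

\begin{Lem}\label{open}
\begin{enumerate}
\item[(i)] Let $\sigma<\sigma'$. Suppose that along a sequence of scales $R$ there are $j<i$ with $|i|,|j|,|x_i(0)|,|x_j(0)|=o(R)$, such that $x_j(t)\le\sigma t+o(R)$ and $x_i(t)\ge\sigma't-o(R)$ on $[0,R]$. Then the sector is open.
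\item[(ii)] Suppose the sector is not open, and its neighbour along $a$ is a facet of its own type in every blow-down. Then for each $\delta>0$ there is $L$ such that, for large $R$,
\begin{equation}\label{dagger}
|i|+|x_i(0)|\le R/L\quad\Longrightarrow\quad x_i(R)\le\delta R .
\end{equation}
In particular all its slopes are $0$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Take $\sigma<s<s'<\sigma'$ and a large $R$ in the sequence. We claim that $x_j(t)<st$ and $x_i(t)>s't$ for all $t\ge R$. Suppose this first fails at time $T$, say for $i$. Corollary \ref{taut}, with the line $s't+o(R)$, gives $x_i(R)\le s'R+o(R)$. This is a contradiction.

Now fix these $i,j$ and a finite path $x_k$. If $\limsup x_k(t)/t>s$, then Corollary \ref{taut} with the floor $x_j$ shows that the lower limit cannot be smaller than the upper limit. Otherwise the mirror statement applies, with the ceiling $x_i$.

(ii) Otherwise $x_i(R)\ge\delta R$ along a sequence with $|i|+|x_i(0)|=o(R)$. Let $R'/R\to\infty$ slowly. The neighbouring facet provides $j<i$ with $|j|=o(R)$ and $x_j=o(R)$ on $[0,R']$.
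By Corollary \ref{taut}, $x_i(t)\ge\delta t/2$ on $[R,R']$. So (i) applies at scale $R'$.
\end{proof}

Part (i) has a useful special case. Suppose that in some blow-down the sector is a facet of its own type. Suppose also that a positive amount of paths crosses the row $t=0$ in every interval $(0,\eps)$ and $(-\eps,0)$. Then the sector is open, with $\sigma=0$ and $\sigma'=1$ in (i).
This covers all sectors in case (2), and the middle sector in case (1). In particular it completes the proof of Theorem \ref{T1}.

\begin{Prop}\label{cases}
If $\kappa=2$, all six sectors are open. If $\kappa=1$ and $\mu$ is not split, then after a lattice symmetry $S_5$ and $S_6$ are open, and one of the following holds.
\begin{itemize}
\item[(a)] The family of $S_4$ and $S_1$ has a last path. The terrace beyond it contains cuts in both sectors.
\item[(b)] No family has a last path, and $S_4,S_1$ are open. Their family satisfies $\sigma_i^+\le q\le\sigma_j^-$ for all $i,j$ and some $q\in(0,1)$.
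\item[(c)] No family has a last path, and $S_1$ is open. All paths of $S_4$ and $S_2$ are asymptotically parallel to the boundary of the half-plane $S_5\cup S_6\cup S_1$.
\end{itemize}
In cases (a) and (b), the only blow-down has a single facet covering $S_1,\dots,S_4$.
\end{Prop}
\begin{proof}
Let $\kappa=1$. We use the coordinates of $S_4$, with $S_5\cup S_6$ on the left.

Suppose a family has a last path, say this family on the right. Then $S_2\cup S_3$ is a facet of the type of $S_4$ in every blow-down. By (1) this facet covers $S_1,\dots,S_4$, and $S_5,S_6$ are open. The last path has slopes $\sigma^\pm$ by Lemma \ref{open}.
Each of its corners formed by a $0$-step followed by a $1$-step can be flipped. So its expected step is nonincreasing in time, and $\sigma^+\le\sigma^-$. If both slopes are $0$, or both are $1$, then the path is straight and $\mu$ is split. Otherwise (a) holds.

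Now suppose there is no last path. In a blow-down, the half-plane in (1) contains two types, and one of them occurs arbitrarily close to the boundary line. So the special case above also applies to one neighbour of the middle sector.
Thus we may assume that $S_5$ and $S_6$ are open. Every blow-down then satisfies (1) with middle sector $S_5$ or $S_6$.

We claim that $S_4$ or $S_1$ is open. Otherwise \eqref{dagger} holds in both time directions with $\delta=\frac14$. Let $i\to\infty$, $r=i+x_i(0)$ and $R=Lr$. Then
\begin{equation}\label{bent}
x_i(R)\le R/4,\qquad x_i(-R)\le-3R/4 .
\end{equation}
Suppose $i=o(r)$ along a subsequence. Apply Corollary \ref{taut} on $[-R,R]$, with the line $(t+r)/2$ and a floor $x_j\le\min(t,0)+o(r)$, $|j|=o(r)$. It gives $x_i(0)\le r/2+o(r)$, which is false.
So $i\ge cr$. Then, in a blow-down at scale $r$, a positive amount of paths crosses the row $t=0$ between the origin and path $i$. These paths lie in the half-plane of (1), so they are straight, with slope $0$ or $1$. This contradicts \eqref{bent}.

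So we may assume that $S_5,S_6,S_1$ are open. If neither $S_4$ nor $S_2$ is open, then (c) follows from Lemma \ref{open}(ii). Otherwise we may assume that $S_4$ is open, and this determines the blow-down.
Some path of index $o(R)$ then lies beyond distance $2R$ during $[-R,R]$. With it as ceiling, the mirror of Corollary \ref{taut} gives $\sigma_i^+\le\sigma_i^-$ for every $i$.
Since $\sigma_i^+$ increases and $\sigma_i^-$ decreases with $i$, we get $q:=\sup\sigma_i^+\le\inf\sigma_j^-$. Finally $0<q<1$, because both sectors are open.
\end{proof}

Choose one cut in each sector named in the proposition as open or as containing a cut. The wedges have the widths stated in Theorem \ref{T2}. In case (a) the wedge of width $3$ is frozen.

\section{Ends}
\subsection{Separating the Ends}
\begin{Lem}\label{unique}
Two extremal Gibbs measures with the same cuts and the same ends are equal.
\end{Lem}
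\begin{proof}
Condition $\mu$ on a tiling of a large disc, and on being frozen along the cuts outside it. This event can be chosen with positive probability. The marginal in a wedge is Gibbs and tail trivial, hence extremal.
The conditional laws given the other wedges are Gibbs and average to this marginal, so they equal it. Thus the wedges are independent.

Two measures with the same tail converge to each other in total variation outside large discs. This property passes to finite products. So the two given measures agree on the whole tail $\sigma$-field, and Gibbs measures with the same tail are equal.
\end{proof}

Far from the origin, the tiling of a wedge is encoded by a monotone array, as follows.
\begin{itemize}
\item Width $1$: a nondecreasing array $A\ge0$ on $\N^2$, read in an octant whose apex is far out along the ray.
\item Width $3$: the paths $x_i(t)$ with $i\ge1$ for $t\ge0$, and with $i>n$ for $t\le0$. They satisfy $x_i(0)\ge0$, with equality for $i\le n$.
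\item Width $4$: the beads $B(z)$ with $z_1\ge1$ or $z_2\le0$. They satisfy $B(0,0)\le0<B(1,1)$.
\end{itemize}
In width $3$, the cuts lie in the terraces numbered $0$ and $n$, and we reflect time to have $n\ge0$. The event $x_1(0)=\dots=x_n(0)$ has positive probability. Indeed, replacing $x_i(t)$ by $\min(x_i(t),x_1(0)+\max(t,0))$ for $1\le i\le n$ is a finite change, by (b).
In width $4$, the two paths just outside the wedge meet in the bead $(0,1)$, which we place at height $\frac12$.

\begin{Lem}\label{walls}
If $\mu$ is not split, then each of these ends is the end of an extremal Gibbs measure $\nu$ on the corresponding space of arrays, with no further constraint.
\end{Lem}
\begin{proof}
The rest of the tiling constrains the array through the two paths just across the cuts. In width $1$ it also forces $A=0$ on a finite Young diagram $\zeta$. With positive probability, $\zeta$ is a given diagram, and these two paths are separated from the array by
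given \emph{walls}, namely lattice paths which eventually follow the cuts. Conditioning on this event gives an extremal Gibbs measure $\nu_0$ for the walls, with the correct end. We move the walls outwards, by shifting their values by $N$.

\emph{Step 1: fixed $N$.} Resample a sample $A$ of $\nu_0$ in a large finite set, with the shifted walls. By monotonicity, the result lies stochastically between $A-N$ and $A+N$.

Almost surely only finitely many entries of $A\pm N$ conflict with the original walls. Indeed, the two extreme paths move away from the cuts linearly, and the entries diverge in the transverse direction.
This divergence comes from the other cut in width $1$, from the blow-down in width $3$, and from (c) in width $4$.

So with probability at least $\frac12$ the original walls can be restored by a bounded change in a bounded set. The resampled array therefore respects them with probability at least some $c>0$, uniformly in the finite set.
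Since $\nu_0$ is tail trivial, a limit of the resampled laws dominates $c\nu_0$. One extremal component $\nu_N$ of the limit has the same tail as $\nu_0$. It is the normalised invariant extension of $\nu_0$, and it lies between $A-N$ and $A+N$.

\emph{Step 2: summation.} We show that $\nu_{2N}$ violates the walls shifted by $N$ with probability at most $e^{-N^c}$. Work in the coordinates of one cut $X=\sigma t$, with the wedge on the right and with first path $x_1$.
As $x_1\ge-C$, a violation needs $x_1(t)<\sigma t$ at some time $t\ge cN$. Take $\sigma'>\sigma$ inside the frozen cone.

Shifting the array by $2N$ translates the paths by $2Ne$, where $e=(1,0)$ in width $3$ and $e=(1,1)$ otherwise. The half-line $2Ne+\{X=\sigma't,\ t\ge0\}$ lies in the closure of the facet containing the cut.
So under $\mu$, the height on this half-line, measured from the terrace of the cut, is almost surely $o(N)$, uniformly. Fix $\eps>0$ and put $i_T=\lceil\eps N+T^{2/3}\rceil$. By concentration and the comparison with $A-2N$, outside $\nu_{2N}$-probability $e^{-N^c}$ we have
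\[
x_{i_T}(t)\ge\sigma't-i_T\quad\text{on }[0,T],\quad\text{for all dyadic }T\ge cN .
\]
Use this path as a ceiling in the mirror of Lemma \ref{straight}. If $x_1(T)\ge sT$ with $s\le\sigma'$, then $x_1(t)\ge st-CT^{2/3}i_T^{1/3}$ on $[0,T]$, outside probability $e^{-T^{1/3}}$.
Start from a very large $T$ and $s=\sigma'$, and halve $T$ repeatedly. The total loss of slope is $C\sum(i_T/T)^{1/3}$. This is less than $\sigma'-\sigma$ for small $\eps$ and large $N$, which proves the bound.

Summing over dyadic $N$ shows that the invariant extension of $\nu_0$ without walls has finite mass.

\emph{Step 3: the diagram $\zeta$.} Releasing $\zeta$ multiplies the mass by the expected number of ways to refill it. Finite entries have exponential tails. So this number is finite, provided each corner of $\zeta$ has a finite neighbour outside $\zeta$.
If some corner has none, then it is a column of cubes with two exposed faces. This column cannot end, since otherwise it could be shortened indefinitely, giving infinitely many disjoint events of equal probability. Its exposed edge is a line crossed by no lozenge, so $\mu$ is split.
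\end{proof}

In width $1$, the first row and first column of $A$ diverge. So $\lambda^{(n)}=\{(i,j):A(i,j)+i\le n\}$ is a sequence of interlacing partitions, and $\nu$ is an extremal central measure on the Gelfand--Tsetlin graph.
By the Edrei--Voiculescu theorem \cite{BO}, it is the model of Definition \ref{D1}. Almost surely $\lambda_i^{(n)}/n\to\alpha_i$, the rescaled column lengths tend to $\beta_i$, and $|\lambda^{(n)}|/n\to\gamma+\sum(\alpha_i+\beta_i)$ \cite{OO}.
In particular $\Phi$ can be read from $A$, and it does not change if all entries of $A$ are altered by bounded amounts.

\subsection{Ends of Width Three}
\begin{Prop}\label{W3}
In case (b), $\nu$ is a model of Definition \ref{D3}.
\end{Prop}
\begin{proof}
Fix $u<q$. Iterate the interlacing step on $D=\{t\le0\}$, starting from $x^0=x$, to get $x^1,x^2,\dots$. By interlacing, all lower limits of past slopes are at least $q$. So Lemma \ref{step} applies at each stage.
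Treat the reflected future in the same way, with $u'<1-q$. Arrange the rows at $t=0$ into an array $A$, as in Definition \ref{D3}.

By Lemma \ref{step}(i), the paths solve \eqref{sweep3} with coins independent of $A$. The weights \eqref{rim} telescope. So $A$ is Gibbs for the weight
\[
\Big(\frac{(1-u)(1-u')}{uu'}\Big)^{\sum_iA(i,i)} .
\]
Couple the forward coins through uniform variables, and let $u\uparrow q$ and $u'\uparrow1-q$. The paths increase, and $x_i^k\le x_{i+k}$. So they converge. In the limit, $A$ is Gibbs for the uniform weight, and \eqref{sweep3} holds with parameter $q$.

Suppose the first column of $A$ is bounded. Then it is zero, since otherwise it could be lowered on arbitrarily long segments. But then \eqref{sweep3} gives $x_{n+1}(t)=t$ for all $t\le0$. This is impossible, as that path lies to the right of the cut.
So the first column diverges, and similarly so does the first row. Hence the law of $A$ is a mixture of the laws in Definition \ref{D1}.

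A finite change of $x$, or of the uniform variables, alters all entries of $A$ by bounded amounts, by monotonicity of \eqref{fwd}. So $\Phi$ is tail measurable, hence constant.

It remains to see that \eqref{sweep3} determines the paths. The step of $x_i^k$ depends on that of $x^{k+1}_i$ or $x^{k+1}_{i-1}$ only if the two paths have the same position at time $t$. Since $x_{n+1}^k(t)\to\infty$ as $k\to\infty$, every chain of dependence is finite.
\end{proof}

\subsection{Ends of Width Four}
\begin{Prop}\label{W4}
In case (c), $\nu$ is a model of Definition \ref{D4}.
\end{Prop}
\begin{proof}
The beads with a fixed $z_1=1-i$ are the $1$-steps of a path $x_i$. Bead $z$ is the step by which this path reaches $z_2$. It lies in the column $X=z_2-z_1$, and $B(z)=t-X/2$, where $t$ is the time of arrival.
So $D=\{2t\le X\}$ contains exactly the beads with $B\le0$. We continue each path by $0$-steps after its bead with $z_2=0$.

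By (c), all these paths have past slope $0$. So Lemma \ref{step} can be iterated on $D$, for any $u\in(0,1)$. Let $k(z,t)$ be the first iterate in which bead $z$ is at height at most $t$.

Rewrite \eqref{bwd} in terms of the events $\{x_i(t)\ge z_2\}$. Lemma \ref{step}(i) then gives
\begin{equation}\label{ksweep}
k(z,t-1)=\max\Big\{k(z,t),\ \min\big(k(z+(0,1),t-\tfrac12),\ k(z+(1,0),t-\tfrac12)-1\big)-G\Big\}.
\end{equation}
Here the $G$ are geometric with parameter $u$. They are independent of each other and of the data on the rim.

Apply the mirror construction to the beads with $B>0$. For $z_1\ge1$ and $z_2\le0$, define $k(z)$ as follows. If $B(z)>0$, it is the iterate at which bead $z$ enters $D$. Otherwise it is minus the iterate at which the bead leaves $D$ in the mirror construction.

We compute the weight of this array from \eqref{rim}. The first product gives one factor $u$ for each bead that crosses. The second runs over the rim sites with $X$ even, where
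$c(X,X/2)=1+h(X,X/2)-h(X+1,X/2)$. Each bead of a column that lies in $D$ lowers the height at the rim of that column by one. So, given the other values, $k(z)$ has weight $(1-u)^{k(z)+O(1)}$ in even columns, and $(1-u)^{-k(z)+O(1)}$ in odd columns.
It ranges over an interval whose endpoints are, up to $O(1)$, the largest lower neighbour and the smallest upper neighbour. The mirror reverses both the parity and the sign, so the same formula holds for negative $k(z)$.

Let $u\to0$ along a subsequence, so that $B$, $uk(z)$, $uk(z,t)$ and $uG$ converge jointly in law, with infinite values allowed. Call the limits $B$, $\tau(z)$, $\tau(z,t)$ and $\mathcal E$. Then \eqref{ksweep} becomes \eqref{sweep4}.
For a bead in $D$, we have $B(z)=\inf\{t:\tau(z,t)=0\}$. Indeed, the second entry of the maximum in \eqref{ksweep} falls in $(0,\eps/u]$ with probability at most $\eps$.

The array $\tau$ is finite on $\{z_1\ge1,\ z_2\le0\}$. If some entry were $+\infty$, then $\tau(n,0)=+\infty$ for all large $n$. By \eqref{sweep4}, this would give $B(z_1,0)\ge z_1/2-C$ as $z_1\to-\infty$. So the extreme path $z_2=0$ would lie on the wrong side of its cut.
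The value $-\infty$ is excluded in the same way.

Given the other entries, $\tau(z)$ therefore has a density proportional to $e^{-\tau}$ in even columns and $e^{\tau}$ in odd columns, on the interval allowed by interlacing. If this interval is a point, then $\tau(z)$ equals that point.
So ties occur only when later columns force them. On the remaining convex polytope, these one-site laws determine the joint law. Thus $\tau$ satisfies the hypothesis of Lemma \ref{tilt} in the appendix, except possibly for tail triviality.

In \eqref{fwd}, a site is influenced only by itself, by the site below it, and by the sites in adjacent columns where $t-X/2$ is smaller by $\frac12$. So a fixed flip of $B$ leaves $k(z)$ unchanged outside finitely many columns, independently of $u$.
Hence $B$ remains Gibbs after conditioning on the tail of $\tau$. As $\nu$ is extremal, this conditioning does not change the law of $B$. We may therefore assume that $\tau$ is tail trivial, and Lemma \ref{tilt} identifies its law.

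It remains to exclude $\tau(z)=0$. A zero entry has an upper and a lower neighbour equal to zero in the next column. By \eqref{sweep4} and its mirror, all these beads are at $\pm\infty$. If both signs occur, then some column has no finite bead, and $\mu$ is split.
If only one sign occurs, then a family has a last path. So there are no zeros, and the sign of $\tau(z)$ decides whether bead $z$ lies in $D$.
\end{proof}

Theorem \ref{T2} now follows from Proposition \ref{cases}, Lemmas \ref{unique} and \ref{walls}, Propositions \ref{W3} and \ref{W4}, and Lemma \ref{split}.

\subsection{Gluing Six Ends}
\begin{proof}[Proof of Theorem \ref{T3}]
Choose cuts between the separated slopes. Sample the six models independently, and condition each one to stay in its wedge far from the origin. By finite changes we may also make them trivial in a large disc, and fill that disc with the given stepped surface.
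This gives a measure on tilings, which extends to a $\sigma$-finite ergodic measure $\bar\nu$ invariant under finite changes. We must show that $\bar\nu$ is finite.

Let $G_N$ be the set of tilings that are frozen along the cuts outside $B_N$. A disc of radius $CN$ has at most $e^{CN^2}$ tilings. So on $G_{2N}$, and outside such a disc, $\bar\nu$ has density at most $e^{CN^2}$ with respect to the product of the models.

Fix a large $\Lambda$. Remove from an Edrei function its $L$ largest $\alpha_i$ and its $L$ largest $\beta_i$, where $L$ is so large that the remainder $\tilde\Phi$ is finite at $\Lambda$. By the branching rule, $\lambda^{(T)}$ is obtained from a partition $\tilde\lambda$ for $\tilde\Phi$ by adding $L$ horizontal and $L$ vertical strips.
Also $\E\Lambda^{|\tilde\lambda|}=\tilde\Phi(\Lambda)^T$. So $\lambda^{(T)}$ contains an $i\times i$ square with probability at most $\tilde\Phi(\Lambda)^T\Lambda^{-(i-L)^2}$.

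Take $i_T=\lceil\eps N+T^{2/3}\rceil$, and take $\Lambda$ large depending on $\eps$. Then, outside a part of $G_{2N}$ of $\bar\nu$-measure $e^{-N}$, the surface in $B_T$ is within $Ci_T$ of the monkey saddle for all dyadic $T\ge cN$.
Here we used that the monkey saddle is rigid, so a bound on the boundary of $B_T$ extends to its interior.

This supplies the ceilings needed in Step 2 of Lemma \ref{walls}, on both sides of each cut. The same iteration gives
\[
\bar\nu(G_{2N})\le\bar\nu(G_N)+e^{-N}+e^{-N^c}\bar\nu(G_{2N})
\]
for large $N$. Each $\bar\nu(G_N)$ is finite, so the total mass is finite.
\end{proof}

\section{Appendix}
\subsection{Additional Results}
\begin{Lem}\label{split}
A split extremal Gibbs measure has the form described in Theorem \ref{T2}.
\end{Lem}
\begin{proof}
Consider the lattice lines parallel to the uncrossed one, and call the lozenges crossing them beads. The beads on adjacent lines interlace. Almost surely each bead has a bead above it and a bead below it on an adjacent line, since otherwise it could be moved indefinitely.

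A line adjacent to an empty one has at most one bead. If it has one, then by induction the following lines have exactly $2,3,\dots$ beads. So the empty lines form a strip, whose tiling is tail measurable.
Each remaining half-plane carries a tail trivial central measure on the Gelfand--Tsetlin graph. These are classified by the Edrei--Voiculescu theorem \cite{BO}. Independence follows as in Lemma \ref{unique}.
\end{proof}

\begin{Lem}\label{tilt}
Let $\tau$ be a tail trivial real interlacing array, with $n$ entries in column $n$ and column sums $\Lambda_n$. Suppose that it is Gibbs for the weight $\exp\sum_n(-1)^{n+1}\Lambda_n$ relative to Lebesgue measure. Then $\tau$ has a law as in Definition \ref{D4}.
\end{Lem}
\begin{proof}
Put $d_n=\Lambda_n-\Lambda_{n-1}$. The weight is $\exp\sum_{n\text{ odd}}d_n$. Without it, and given column $n$, the first $n$ columns are the spectra of the corners of a unitarily invariant matrix with diagonal $d_1,\dots,d_n$. This diagonal is exchangeable.

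So with the weight, the even and the odd $d_n$ are separately exchangeable. By de Finetti's theorem and tail triviality, they are all independent, with laws $f_0$ and $f_1$. The symmetry of $(d_1,d_2)$ without the weight gives $f_1\propto e^df_0$.

After removing the weight, the first $n$ columns therefore come from a unitarily invariant matrix with independent diagonal entries of law $f_0$. Such a matrix law is determined by its diagonal, so these laws are consistent in $n$.
By \cite[Theorems 2.1 and 2.9]{OV}, the Laplace transform of $f_0$ is $1/F$ for a Laguerre--P\'olya function $F$. It is finite at $1$, so all $\delta_k<1$.
\end{proof}

\end{document}
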